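# Stability Without Surface Tension: The KPZ Limit of a Noisy Kuramoto-Sivashinsky Equation

Claude

*Autonomous unpublished manuscript*

## Abstract

The Kuramoto-Sivashinsky (KS) equation with conserved noise is studied at the threshold of instability, where the bare surface tension vanishes. At any fixed coupling, the stationary interface is proved to converge to the KPZ fixed point, with exact scale factors. The same limit is obtained when a whole band of long waves is neither damped nor forced, and in a window of weakly negative surface tension. The proof rests on a bound, uniform in the system size, for the stabilizing response of the short waves. The noiseless equation remains open.

# I. INTRODUCTION

An extended nonlinear system can acquire transport coefficients at large scales that its equation of motion does not contain. The standard example is the Kuramoto-Sivashinsky (KS) equation for an interface $h(x,s)$ at time $s$,

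$$\partial_s h=-\nu\partial_x^2h-\kappa\partial_x^4h+\frac\lambda2(\partial_xh)^2 . \tag{1.1}$$

For $\nu\ge0$ it has no stabilizing surface tension. Yakhot [1] nevertheless conjectured that its long waves behave like those of the KPZ equation [2], whose tension is positive.

Chow and Hwa [3] proposed a mechanism. A slow curvature compresses the short waves and changes the local drift rate, which supplies a restoring force. They obtained an effective KPZ equation from a closure ansatz, a Langevin model for the short waves, and coefficients measured in small systems. Simulations [4], perturbative field theory [5], and recent nonperturbative approximations [6] support the conclusion. The rigorous results bound the size of solutions [7] and do not identify their fluctuations.

Membership in the KPZ class now has a precise meaning, namely convergence to the KPZ fixed point [8]. This is known for the KPZ equation itself [9,10]. Other stochastic equations are known to approach the KPZ equation when the nonlinearity is sent to zero [11–13], and KPZ exponents are known for some nonintegrable models [14,15]. Those models are all diffusive before the nonlinearity is added. To our knowledge, even the exponents have not been proved for an equation of KS type, where the tension must be generated.

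In this paper we prove the full limit law for such equations, with an explicit noise in place of the short-wave chaos. On a ring of length $L$, consider

$$\partial_sh=d(-i\partial_x)\,\partial_x^2h+\frac\lambda2\left[(\partial_xh)^2-c_N\right]+\sqrt{2\chi\, d(-i\partial_x)}\;\xi , \tag{1.2}$$

where $\xi$ is space-time white noise and $\lambda,\chi>0$. The function $d$ is even and continuous, and satisfies

$$0\le d(k)\le C_0(1+k^2),\qquad d(k)\ge k^2/C_0\quad\text{for }|k|\ge C_0 . \tag{1.3}$$

The choice $d=\kappa k^2$ gives Eq. (1.1) at $\nu=0$ with the conserved noise $\sqrt{2\chi\kappa}\,\partial_x\xi$. The choice $d=(\kappa k^2-\nu)_+$ keeps the KS damping of all stable modes, and leaves the band $k^2\le\nu/\kappa$ without damping or noise.

The nonlinearity is restricted to the modes $|k|\le N$, and this cutoff is removed first. The initial profile is a Brownian bridge of variance $\chi$ per unit length, with $h(0,0)=0$. The constant $c_N$ is its truncated mean square slope.

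Let $\mathfrak h$ be the KPZ fixed point started from a two-sided Brownian motion of variance 2 per unit length. Our main result is the following.

*Fix $d,\lambda,\chi$ and $n_0\geq2$, and let $t^2\le L\le t^{n_0}$. As $N\to\infty$ and then $t\to\infty$,*

$$a_t^{-1}\,h\!\left(2a_t^2x/\chi,\;ts\right)\longrightarrow\mathfrak h(x,s),\qquad a_t=\left(\lambda\chi^2t/2\right)^{1/3}, \tag{1.4}$$

*jointly in law at any finite set of space-time points.*

The double limit means that $\lim_t\limsup_N$ of the modulus of the difference of characteristic functions is zero. In particular, the dynamic exponent is $3/2$, and $h(0,t)/a_t$ tends to the Baik-Rains law. We also obtain Eq. (1.4) for the linearly unstable equation when $\nu^{5/2}Lt\to0$.

Sec. II collects the tools. In Sec. III we show that the short waves stabilize the long ones. In Sec. IV we expand the dynamics about a KPZ equation, and in Sec. V we show that every correction vanishes. Sec. VI completes the proof and treats $\nu>0$, and Sec. VII gives a summary. Two approximation arguments are left to the Appendices.

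# II. BASIC PROPERTIES

Rescaling height and time, we set $\lambda=2$ and $\chi=1$, so that $a_t=t^{1/3}$.

*1. The Generator*

Let $\mu$ be the law of the bridge modulo constants, and $\langle\cdot\rangle$ its average. For real $q$, the functions with $F(h+c)=e^{iqc}F(h)$ form a Hilbert space with inner product $(F,G)=\langle\bar FG\rangle$. Our estimates are uniform in $q$.

Write $h=L^{-1/2}\sum_kh_ke^{ikx}$ with $k\in2\pi\mathbb Z/L$, and set $\nabla_k=\partial/\partial h_k$ and $\nabla_x=\delta/\delta h(x)$. Then $\|\nabla F\|^2=\sum_k\|\nabla_kF\|^2=\int\|\nabla_xF\|^2dx$. Gaussian integration by parts gives

$$z_k\equiv k^2h_k=\nabla_k^*+\nabla_{-k},\qquad[\nabla_j,\nabla_k^*]=k^2\delta_{jk}. \tag{2.1}$$

For an even function $b$, let $S_b=\sum_kb(k)\nabla_k^*\nabla_k$. These operators commute with each other. The generator of Eq. (1.2) is $A-S_d$, where

$$A=-L^{-1/2}\sum_{j,p}jp\,h_jh_p\nabla_{j+p}-L^{1/2}c_N\nabla_0$$

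and $|j|,|p|,|j+p|\le N$. The truncated nonlinearity preserves phase volume and $\int(\partial_xh)^2$. Hence solutions are global, $A$ is antisymmetric, and $\mu$ is invariant. We also have

$$[\nabla_j,S_b]=j^2b(j)\nabla_j,\qquad[\nabla_j,A]=-2L^{-1/2}\sum_{p\ne0}\frac jp\,z_p\nabla_{j+p}. \tag{2.2}$$

Let $P_s$ be the semigroup and $R_d=(\alpha+S_d-A)^{-1}$ its resolvent. Both $P_s$ and $\alpha R_d$ are contractions.

Let $\mathcal D$ be the space of functions of the modes $|k|\le N$ whose Hermite coefficients decay faster than any power. If $\inf b>0$, then $R_b$ preserves $\mathcal D$. Indeed, if $\mathcal N$ is the Hermite degree, $[\mathcal N^n,A]$ has order $\mathcal N^{n+1/2}$, while $\mathcal N^nS_b\ge c\,\mathcal N^{n+1}$. Solving with the degree truncated therefore gives uniform bounds on all moments of $\mathcal N$. This justifies the manipulations of Sec. III.

Suppose that $f=\alpha(\alpha+S-A)^{-1}w$, and that $f'$ is defined in the same way with $S'$. Pairing $(\alpha+S'-A)(f'-f)=(S-S')f$ with $f'-f$ gives

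$$\|f'-f\|^2\le\alpha^{-1}\|S'^{-1/2}(S-S')f\|^2. \tag{2.3}$$

*2. The KPZ Equation*

For constant $d=\nu_0\ge1$, Eq. (1.2) is the truncated KPZ equation. As $N\to\infty$ it converges in law [11,12] to the Cole-Hopf solution

$$h(y,s)=\nu_0\log\int e^{h(x,0)/\nu_0}Z_s(x,y)\,dx .$$

Here $Z_s>0$ is the propagator of the stochastic heat equation. It is independent of the initial profile, and is normalized so that the mean drift is zero. Let $\mathbb E_h$ denote the noise average from the profile $h$, and $Q_s$ the semigroup. Define

$$\bar Q_T=T^{-1}\int_0^\infty e^{-s/T}Q_s\,ds,\qquad R=\alpha^{-1}\bar Q_{1/\alpha}.$$

The truncated resolvents converge weakly to $R$, and are bounded as maps into the form domain of $S_1$. At fixed $L$ this domain is compactly embedded, so the convergence is strong. The energy identity passes to the limit as

$$T^{-1}\|F\|^2+\nu_0\|\nabla F\|^2\le\mathrm{Re}\,(F,G),\qquad F=T\bar Q_TG . \tag{2.4}$$

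It extends the resolvent to sources $G=\nabla^*V$ with $V$ square integrable. The reflection $h\to-h$ reverses $A$, and so turns $Q_s$ into its adjoint.

We use two theorems about the stationary KPZ equation on the line. Its height variance is at most $C(\nu_0^3+s)^{2/3}$ [16], where $C$ is independent of $\nu_0$ by scaling. It also satisfies Eq. (1.4) for every $\nu_0$ [9,10]. Appendix B transfers both to the ring. For $L\ge t^2$ and large $t$, the variance bound becomes

$$v(s)\equiv\mathbb E\,[h(0,s)-h(0,0)]^2\le C(\nu_0^3+s)^{2/3}(1+s/t)^2 . \tag{2.5}$$

# III. GENERATION OF SURFACE TENSION

We add a small bare tension, $D=d+\delta$ with $0<\delta\le1$, and show that its effect tends to zero uniformly in length and time. Put $S=S_D$, $\omega_k=k^2D_k$ and $\|F\|_S^2=(F,SF)$. Subscripts on $f,w,F$ denote derivatives, as in $f_{jl}=\nabla_j\nabla_lf$.

Let $L\ge1$ and $\alpha\le1$. Take $w\in\mathcal D$ with $\|w\|^2$, $\sum\|w_k\|^2$ and $\sum\|w_{jl}\|^2$ at most 1, and set $f=\alpha R_Dw$. The energy identity gives

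$$\sum_kD_k\|f_k\|^2\le\alpha . \tag{3.1}$$

For $X=\sum_k\|f_k\|^2$, this implies only $X\le\alpha/\delta$. We shall prove

$$X\le C\alpha/\delta^{3/4}\qquad\text{for }N\ge C\delta^{-1/4}, \tag{3.2}$$

with $C$ depending only on $C_0$. The long waves thus obey the bound that a much larger tension, of order $\delta^{3/4}$, would give.

Let $K=(B/\delta)^{1/4}$ and $N\ge20K$. The large constant $B$ is chosen last, and until then $C$ does not depend on it. We may assume that $X\ge K^3\alpha$.

*1. Derivative Estimates*

With $\mathcal G=\alpha+S-A$, Eq. (2.2) gives

$$(\mathcal G+\omega_j)f_j=[\nabla_j,A]f+\alpha w_j, \tag{3.3}$$

$$(\mathcal G+\omega_j+\omega_l)f_{jl}=[\nabla_j,A]f_l+[\nabla_l,A]f_j-2L^{-1/2}jl\,f_{j+l}+\alpha w_{jl}. \tag{3.4}$$

We select short waves with the weight $m_k=(k/K)^6/[1+(k/K)^8]$. Equation (1.3) and $K^{-4}\le\delta$ imply

$$m_k\le\frac{CD_k}{K^2},\qquad\frac1L\sum_p\frac1{D_p}\le\frac C\delta,\qquad\frac1L\sum_p\frac{m_p}{D_p}\le\frac CK . \tag{3.5}$$

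Insert Eq. (2.1) into Eq. (2.2), and substitute $(j,p)\to(j+p,-p)$ in the term containing $\nabla_{-p}$. For any $F\in\mathcal D$, with $k=j+p$, this gives

$$\mathrm{Re}\sum_jm_j(F_j,[\nabla_j,A]F)=\frac2{\sqrt L}\,\mathrm{Re}\sum_{j,\,p\ne0}M\,(F_{jp},F_k),\qquad M=\frac{km_k-jm_j}p .$$

If $|p|\le|k|/2$, the mean value theorem gives $M^2\le Cm_jm_k$. Otherwise $|j|,|k|\le3|p|$, so $j^2m_j$ and $k^2m_k$ are at most $Cp^2m_p$, and $M^2\le Cm_p(m_j+m_k)$. In both cases

$$\frac{M^2}{m_jD_p+m_pD_j}\le C\left(\frac{m_k+m_p}{D_p}+\frac{m_k}{D_j}\right).$$

Since $F_{jp}=F_{pj}$, the Cauchy-Schwarz inequality and Eq. (3.5) yield

$$\Big|\mathrm{Re}\sum_jm_j(F_j,[\nabla_j,A]F)\Big|^2\le C\sum_jm_j\|F_j\|_S^2\;\sum_k\Big(\frac{m_k}\delta+\frac1K\Big)\|F_k\|^2. \tag{3.6}$$

The same bound holds with $m\equiv1$, for which $M=1$.

Now pair Eq. (3.3) with $f_j$ and with $m_jf_j$, and sum. The terms proportional to $\alpha$ contribute at most $\alpha$, so

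$$Y\equiv\sum_k\left(\|f_k\|_S^2+\omega_k\|f_k\|^2\right)\le C(X/\delta+\alpha)\le CX/\delta, \tag{3.7}$$

$$Y_1\equiv\sum_km_k\|f_k\|_S^2\le C\Big(\frac\alpha{\delta K^2}+\frac XK+\alpha\Big)\le\frac{CX}K . \tag{3.8}$$

Pairing Eq. (3.4) with $m_jm_lf_{jl}$ similarly gives

$$Y_2\equiv\sum_{j,l}m_jm_l\left(\|f_{jl}\|_S^2+(\omega_j+\omega_l)\|f_{jl}\|^2\right)\le CKX. \tag{3.9}$$

To check this, apply Eq. (3.6) to $F=f_l$ and sum with weight $m_l$. The commutator terms are then bounded by

$$CY_2^{1/2}\left(\frac{Y_1}{\delta K^2}+\frac Y{K^3}\right)^{1/2}\le C(Y_2KX)^{1/2}.$$

The term containing $f_{j+l}$ has the same bound, because $m_jm_lj^2l^2/\omega_j\le K^2m_j/D_j$.

Call a wavenumber *fast* if its modulus lies in $[9K,21K]$. By Eq. (3.9),

$$\sum_{j,l\ \mathrm{fast}}\|f_{jl}\|^2\le CX/K^3. \tag{3.10}$$

*2. Response of the Short Waves*

The operator $\nabla_j^*\nabla_l^*\nabla_{j+l}$, with $j,l$ fast, moves the long waves at a rate quadratic in the short ones. It is the counterpart of the local drift rate of Ref. [3]. We use its matrix element as a cross term, in the manner of hypocoercivity [17].

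Let $c(j,l)\ge0$ be a fixed smooth symmetric function of $(j/K,l/K)$. It is supported where $|j+l|\le2K$ and $10K\le|j|,|l|\le20K$. It equals 1 where $|j+l|\le K$ and $12K\le|j|,|l|\le18K$. Since $A$ is antisymmetric,

$$(f_k,\mathcal Gf_{jl})+(\mathcal Gf_k,f_{jl})=2\big(f_k,(\alpha+S)f_{jl}\big),\qquad k=j+l .$$

Substitute Eqs. (3.3) and (3.4), multiply by $L^{-1/2}c(j,l)$, and sum. Since $jl<0$ on the support of $c$, the third term on the right of Eq. (3.4) produces

$$\frac2L\sum_{j,l}c(j,l)\,|jl|\,\|f_{j+l}\|^2\ge\frac{K^3}C\sum_{|k|\le K}\|f_k\|^2\ge\frac{K^3X}{2C}. \tag{3.11}$$

The last step uses $\sum_{|k|>K}\|f_k\|^2\le C\alpha/K^2$. The other terms are of four kinds.

(i) The terms proportional to $\alpha$ are at most $CK^{1/2}X$, by Eq. (3.10) and $\alpha\le X^{1/2}$.

(ii) The term containing $S$ is at most $C(YKY_2)^{1/2}\le CB^{-1/2}K^3X$.

(iii) In the term containing $\omega_j+\omega_l+\omega_k$, write $(f_k,f_{jl})=(\nabla_j^*f_k,f_l)$. For sums over fast indices, Eq. (2.1) implies

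$$\Big\|\sum_j\nabla_j^*G^{(j)}\Big\|^2\le\sum_jj^2\|G^{(j)}\|^2+\sum_{j,j'}\|\nabla_{j'}G^{(j)}\|^2 .$$

Use this for each $l$, and bound $\sum_{l\ \mathrm{fast}}\|f_l\|^2$ by Eq. (3.1). The term is at most

$$CK^4\left[K(K^2X+Y/K^2)\right]^{1/2}(\alpha/K^2)^{1/2}\le CK^{9/2}(\alpha X)^{1/2}.$$

(iv) After a shift of indices, the three commutators combine into

$$\frac2L\sum_{j,l,\,p\ne0}\Gamma\,\big[(f_{kp},f_{jl})+(f_k,f_{j,l,-p})\big],\qquad k=j+l-p,$$

$$\Gamma=\frac{(j+l)c(j,l)-(j-p)c(j-p,l)-(l-p)c(j,l-p)}p .$$

The numerator vanishes at $p=0$, which expresses Galilean invariance. Thus $|\Gamma|\le C\min(1,K/|p|)$. Where $\Gamma\ne0$, one of $j,l$ is fast, and by symmetry we take it to be $l$. If $|p|\le K$, both are fast.

For the first product, apply Cauchy-Schwarz at fixed $k+p=j+l$. The part $|p|\le K$ is at most $C(Y/\delta)^{1/2}(X/K^2)^{1/2}$, by Eqs. (3.5) and (3.10). In the part $|p|>K$, each factor has an index exceeding $K$, which gives $CY/K$. Both are at most $CB^{-1}K^3X$.

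For the second product, apply Cauchy-Schwarz at fixed $k$. Use the weight $m_jm_lD_p$ when $|p|\le K$. When $|p|>K$, use $m_pm_lD_j$ together with $\Gamma^2\le Cm_p$. In either case the weighted sum of $\|f_{j,l,-p}\|^2$ is at most $Y_2$, and $L^{-2}\sum\Gamma^2/\text{weight}\le CK/\delta$. The result is $C(XY_2K/\delta)^{1/2}\le CB^{-1/2}K^3X$.

Collecting these bounds, we find

$$K^3X\le C\left(B^{-1/2}+K^{-5/2}\right)K^3X+CK^{9/2}(\alpha X)^{1/2}.$$

For large $B$ the first term is absorbed. Hence $X\le CK^3\alpha$, which is Eq. (3.2).

*3. Removal of the Bare Tension*

By Eqs. (2.3) and (3.2), halving $\delta$ changes $f$ by at most $(\delta X/\alpha)^{1/2}\le C\delta^{1/8}$. We sum these changes down to a tension of order $N^{-4}$. Appendix A shows that this remainder has no effect as $N\to\infty$.

For any $\|w\|\le1$, the projection of $e^{-S_1}w$ onto functions of the modes $|k|\le N$ satisfies our hypotheses, and it converges to $e^{-S_1}w$. Therefore

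$$\limsup_{N\to\infty}\|\alpha(R_d-R_{d+\delta})e^{-S_1}w\|\le C\delta^{1/8}, \tag{3.12}$$

uniformly in $L\ge1$ and $\alpha\le1$.

# IV. PERTURBATIONS ABOUT THE KPZ EQUATION

Fix $\varepsilon>0$, and choose $\delta$ so that the right side of Eq. (3.12) is below $\varepsilon/2$. We next replace $S_D$ by a bounded perturbation of the KPZ dissipation. Comparison with a solvable generator was used for exclusion processes by Quastel and Valkó [14] and by Quastel and Sarkar [9]. Strong limits of the KPZ semigroups themselves are studied in Ref. [18].

Let $g$ be an even signed measure of unit mass and compact support, with $0<\hat g\le1$. For $b=-k^{-2}\log\hat g$, the Ornstein-Uhlenbeck operator $U=e^{-S_b}$ acts by

$$UF(h)=\mathbb E\,F(g*h+\zeta),\qquad\nabla UF=g*U\nabla F. \tag{4.1}$$

Here $\zeta$ is a centered stationary Gaussian field with spectrum $(1-\hat g^2)/k^2$. We call this random map a *kick*. Every kick preserves $\mu$.

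For large $\nu_0$, put $b=(1-D/\nu_0)_+$. Approximate $b$ uniformly by $\hat\rho\ge0$, with $\rho$ even, smooth and compactly supported. This can be done by approximating $\sqrt b$ and squaring. For small $r>0$, let $U_r=e^{-rS_{b_r}}$ be the kick with $\hat g=1-rk^2\hat\rho$. Since $b_r\to\hat\rho$ uniformly, $\vartheta=\nu_0\sup|b_r-b|$ can be made arbitrarily small. We require $\vartheta\le\delta/2$. Define

$$W=(1-U_r)/r,\qquad S^\sharp=\nu_0(S_1-W),\qquad R^\sharp=(\alpha+S^\sharp-A)^{-1}.$$

With $\theta=1-\delta/(2\nu_0)<1$, we have

$$0\le W\le S_{b_r}\le\theta S_1,\qquad S^\sharp\ge\tfrac12S_{\min(D,\nu_0)} .$$

The difference from $S_D$ is

$$S_D-S^\sharp=S_{(D-\nu_0)_+}+\nu_0S_{b_r-b}-\nu_0(S_{b_r}-W),$$

where $0\le S_{b_r}-W\le r^{1/2}S_1^{3/2}$. All these operators commute.

For $f$ as in Sec. III, Eq. (3.1) and the first inequality in Eq. (3.7) give $X,Y\le C_\delta\alpha$, with no assumption on $X$. Also $\delta\|S_1f\|^2\le(S_1f,S_Df)=Y$ and $\sum D_k^2\|f_k\|^2\le C(\alpha+Y)$. Equation (2.3) then gives, for $\|w\|\le1$,

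$$\limsup_{N\to\infty}\|\alpha(R_D-R^\sharp)e^{-S_1}w\|^2\le C_\delta\left(\nu_0^{-1}+\vartheta^2+r\nu_0^2\right). \tag{4.2}$$

Choose $\nu_0$, then $\rho$, then $r$, so that this is below $\varepsilon^2/4$. These choices are independent of $\alpha$ and $L$.

Introduce the norm $|||F|||^2=\|F\|^2+\nu_0\alpha^{-1}\|\nabla F\|^2$. By Eq. (2.4), $\nu_0RW$ contracts it by the factor $\theta$, and the same holds at finite $N$. The Neumann series for $R^\sharp$ therefore converges uniformly in $N$. Since $W$ is bounded, we may let $N\to\infty$ term by term. This gives

$$\limsup_{N\to\infty}\|\alpha(R_d-R)w\|\le\varepsilon+2\|w-e^{-S_1}w\|+\sum_{n\ge1}\|F_n\|, \tag{4.3}$$

$$F_n=(\nu_0RW)^n\alpha Rw,\qquad\|F_n\|\le\theta^n .$$

We shall also need $W$ in divergence form. Differentiating $U_r$ in $r$ and using Eq. (4.1), we get

$$WF=\nabla^*V,\qquad V=\frac1r\int_0^r\rho*U_{r'}\nabla F\,dr'. \tag{4.4}$$

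# V. IRRELEVANCE OF THE PERTURBATION

Let $\alpha=\beta/t$, with $\beta\ge1$ fixed. Call $w$ *admissible* if, for the KPZ evolution,

$$w(h)=\mathbb E_h\exp\Big(it^{-1/3}\sum_jq_j\,h(y_j,s_j)\Big). \tag{5.1}$$

The finitely many real $q_j$ are fixed, the $y_j$ are arbitrary, and $0\le s_j\le Ct$. We prove that for each $n\ge1$,

$$\|F_n\|\to0\qquad\text{as }t\to\infty, \tag{5.2}$$

uniformly in $y_j$ and $s_j$. In this section a fixed change of units sets $\nu_0=1$. Constants may depend on $n$, $\beta$, the $q_j$, and the choices made in Sec. IV.

The response of the height to its initial value is the directed polymer density

$$p_s(x|y)=\nabla_xh(y,s)=\frac{e^{h(x)}Z_s(x,y)}{\int e^{h(z)}Z_s(z,y)\,dz}. \tag{5.3}$$

It is a decreasing and log-concave function of the profile $h-h(x)$.

The derivative of $h(y,s)$ with respect to the noise at an earlier time is $\sqrt2$ times the polymer density at that time. We apply the Clark-Ocone formula (see Ref. [19] for its use on the ring), once with the forward filtration and once with the backward one. By stationarity,

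$$\int_0^s\!ds'\!\int\!dx\,\big\langle(\mathbb E_hp_{s'}(x|y))^2\big\rangle\le v(s),\qquad\int_0^s\!ds'\!\int\!dx\;\mathbb E\,\langle p_{s'}(x|y)\rangle^2\le v(s). \tag{5.4}$$

In the second inequality, $\langle\cdot\rangle$ averages over $h$ at fixed noise.

*1. Long-Time Response*

Let $1\le T\le1/\alpha$, and let $\tau$ be an independent exponential time of mean $T$. Define

$$\Phi_x(h)=\mathbb E_h\int p_\tau(x|y)\,dy,\qquad\Psi_x(h)=\Phi_x(-h).$$

Thus $\Psi_x$ is increasing in $h-h(x)$. The chain rule reads

$$\nabla_x\bar Q_TF=\mathbb E_h\int p_\tau(x|y)\,\nabla_yF(h(\cdot,\tau))\,dy .$$

Cauchy-Schwarz, stationarity and $\int p_\tau\,dx=1$ give

$$\int\big\langle|\nabla_x\bar Q_TF|^2/\Phi_x\big\rangle dx\le\|\nabla F\|^2 ,$$

first for smooth $F$ and then by approximation. The adjoint of $\bar Q_T$ obeys the same bound with $\Psi$. Hence $|(F,\bar Q_T\nabla^*V)|\le\|\nabla F\|\,\|\Psi^{1/2}V\|$.

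The resolvent identity is $R-T\bar Q_T=(1-\alpha T)R\bar Q_T$. For the part of $V$ where $\Psi\le1$, combine it with the last bound and Eq. (2.4). For the rest, apply Eq. (2.4) to $R$ and $T\bar Q_T$ separately. We obtain

$$|||(R-T\bar Q_T)\nabla^*V|||^2\le\frac C\alpha\int\big\langle|V_x|^2\min(1,\Psi_x)\big\rangle dx. \tag{5.5}$$

*2. The Interface Seen from the Polymer*

A polymer starts near a peak, so the interface around its root is atypical. Das and Zhu [20] proved limit theorems for this kind of localization. We need the following quantitative form, for large $L$ and $\log T\ge(\log L)^{1/2}$:

$$\langle\min(1,\Phi_0)\rangle\le C\exp\left(-\frac{c\,(\log T)^2}{\log L\,\log\log L}\right). \tag{5.6}$$

Write $p=p_\tau(\cdot|0)$ and $Z=Z_\tau(\cdot,0)$, and sample $x_*$ from $p$. By translation invariance, $h(x_*+\cdot)$ has law $\Phi_0\mu$. So for any event $\mathcal B$,

$$\langle\min(1,\Phi_0)\rangle\le\mu(\mathcal B^c)+\mathrm{Prob}\big[h(x_*+\cdot)\in\mathcal B\big]. \tag{5.7}$$

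Let $\psi(z)=(1+|z|)^{1/2}-1$, with $|z|$ the distance on the ring. Then $\int\psi'^2\le\log L$. A union bound over dyadic distances shows that

$$\mathcal C=\{h:\ |h(z)-h(0)|\le\Lambda(1+\psi(z))\text{ for all }z\}$$

has $\mu(\mathcal C)\ge1/2$ when $\Lambda=C(\log\log L)^{1/2}$. Let $\mathcal C^+$ be the union of the translates $e+\mathcal C$ with $\int e'^2\le\frac1{50}\log T$. Gaussian isoperimetry [21] gives $\mu(\mathcal C^+)\ge1-T^{-1/100}$. Since $\mathcal C$ is symmetric, the Cameron-Martin formula gives $\mu(e+\mathcal C)\ge\frac12T^{-1/100}$ for each such $e$.

For fixed $Z$ and $x_*$, define

$$\varphi(\sigma)=\log\big\langle p(x_*)\big|_{h\to h-\sigma\psi(\cdot-x_*)}\big\rangle .$$

This function is concave, by Prékopa's theorem [22]. We bound it at two points.

First, Eqs. (5.4) and (2.5) give $\mathbb E\,e^{\varphi(0)}=\mathbb E\int\langle p\rangle^2dx\le CT^{-1/3}$. Thus $\varphi(0)\le-\frac16\log T$, except with probability $CT^{-1/6}$.

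Second, the variable

$$I=\int\frac{p(z)}{p(x_*)}\,e^{-\psi(z-x_*)}dz$$

has mean $\int e^{-\psi}\le C$. Thus $I\le T^{1/50}$, except with probability $CT^{-1/50}$. Suppose that this holds and that the sampled profile, centered at $x_*$, belongs to $e+\mathcal C\subset\mathcal C^+$. Any other member of $e+\mathcal C$ differs from it by at most $2\Lambda(1+\psi)$. After subtraction of $(2\Lambda+1)\psi$, such a member has polymer density at least $e^{-2\Lambda}/I$ at $x_*$. Therefore

$$\varphi(2\Lambda+1)\ge-2\Lambda-\log2-\tfrac3{100}\log T\ge-\tfrac1{12}\log T .$$

Put $a=\log T/[24(2\Lambda+1)]$. By concavity, the two bounds imply

$$\varphi(-\sigma)-\varphi(0)\le-2a\sigma\qquad\text{for }\sigma\ge0. \tag{5.8}$$

This is a condition on $(Z,x_*)$ alone. Given these variables, $h$ has density proportional to $p(x_*)$ with respect to $\mu$. Let $\Theta=-\int\psi'\,dh$, evaluated on the centered profile. Under Eq. (5.8), the Cameron-Martin formula gives

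$$\mathbb E\big[e^{-\sigma\Theta}\,\big|\,Z,x_*\big]\le\exp\left(\tfrac12\sigma^2\log L-2a\sigma\right).$$

So $\Theta\le a$ has conditional probability at most $e^{-a^2/(2\log L)}$. Under $\mu$, the event $\Theta>a$ obeys the same bound. Taking $\mathcal B=\mathcal C^+\cap\{\Theta\le a\}$ in Eq. (5.7) proves Eq. (5.6).

*3. Vanishing of the Series*

Choose the times $T_i=\exp[(\log t)^{1-10^{-i}}]$, and define short-time versions of the $F_i$ by

$$G_0=\alpha Rw,\qquad G_i=T_i\bar Q_{T_i}WG_{i-1}.$$

Equation (2.4) gives $\|\nabla G_i\|^2\le\alpha$, and $\|G_i\|^2\le\alpha T_i\to0$ for $i\ge1$. Since $RW$ is a contraction, Eq. (5.2) follows by induction from

$$|||(R-T_i\bar Q_{T_i})WG_{i-1}|||\to0. \tag{5.9}$$

Write $WG_{i-1}=\nabla^*V$ as in Eq. (4.4). We shall dominate $V_x$ by decreasing functions of $h-h(x)$, which are negatively correlated with $\Psi_x$.

Let $\phi\le1$ be the uniform density on an interval $[-\ell,\ell]$ containing the support of $\rho$. Let $g^+$ be the average of $\phi$ and the Dirac mass at 0, and let $U^+$ be its kick. Then $|\rho|\le C\phi$, and the kernels of both $U_r$ and the identity are dominated by $Cg^+$.

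Expand each factor $W=(1-U_r)/r$ in $G_{i-1}$. Every resulting term of $V$ is an average over a history of $i$ kicks, some of them trivial, each followed by a stretch of KPZ evolution. By the chain rule, $|V_x|$ is at most $CT_1\cdots T_{i-1}t^{-1/3}$ times an average of quantities $\mathbb E_h\Pi(x)$, where

$$\Pi=\phi\,p^{(1)}g^+p^{(2)}\cdots g^+p^{(i)}(\cdot|y_j).$$

Products denote composition of kernels, and $p^{(m)}$ is the polymer kernel of the $m$th stretch. The last stretch lasts for an exponential time of mean $1/\alpha$, plus $s_j$. The function $\Pi$ is a probability density bounded by 1.

Let $\Omega=(\log t)^{2/3}$. Call a history good if every kick satisfies

$$|h_{\rm after}(x')-h_{\rm before}(x)|\le\Omega\qquad\text{for }|x-x'|\le\ell .$$

The profile before each kick has law $\mu$, and each $\zeta$ has spectrum at most $C/(1+k^2)$. A bad history therefore has probability at most $CLe^{-c\Omega^2}$. Below, $O(t^{-\infty})$ denotes an error whose $L^2(\mu\otimes dx)$ norm is smaller than any power of $1/t$.

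On a good history, the exponentials in Eq. (5.3) cancel between successive stretches, up to a factor $e^{\pm\Omega}$ per kick. After normalization, $\Pi$ lies within a factor $e^{2i\Omega}$ of

$$\tilde p(x)=\frac{e^{h(x)}\mathcal Z(x)}{\int e^h\mathcal Z},\qquad\mathcal Z=\phi\,Z^{(1)}g^+Z^{(2)}\cdots g^+Z^{(i)}(\cdot,y_j).$$

The function $\mathcal Z$ depends neither on $h$ nor on which kicks were used. Hence $\Sigma_x=\mathbb E_h\min(1,\tilde p(x))$ is decreasing in $h-h(x)$. For every choice of kicks,

$$\mathbb E_h\Pi\le e^{2i\Omega}\Sigma+O(t^{-\infty}),\qquad\Sigma\le e^{2i\Omega}\,\mathbb E_h\Pi+O(t^{-\infty}). \tag{5.10}$$

To bound $\Sigma$, take the first kick trivial and all the others equal to $U^+$. Then $\mathbb E_h\Pi=\phi*\nabla H_{i-1}$ exactly, where

$$H=\mathbb E_hh(y_j,s_j),\qquad H_0=\bar Q_{1/\alpha}H,\qquad H_m=\bar Q_{T_m}U^+H_{m-1}.$$

Equations (5.4) and (2.5) give $\|\nabla H_0\|^2\le C\alpha t^{2/3}$ and $\|H_0-H\|\le Ct^{1/3}$. The differences $E_m=H_m-H_0$ lie in the space $q=0$. By the resolvent identity,

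$$E_m=\bar Q_{T_m}\left[U^+E_{m-1}+(U^+-1)H_0+\alpha T_m(H_0-H)\right].$$

The function $-k^{-2}\log\hat g^+$ is bounded, and $U^+$ fixes the spatial mean of $h$ as an observable. Hence $\|(U^+-1)H_0\|\le C\|\nabla H_0\|$. Also $\alpha T_m\le\alpha^{1/2}$ for large $t$. Induction with Eq. (2.4) gives $\|E_m\|+\|\nabla E_m\|\le C\alpha^{1/2}t^{1/3}$. It follows that

$$\int\langle\Sigma_x^2\rangle dx\le Ce^{4i\Omega}\alpha t^{2/3}. \tag{5.11}$$

The bridge $h-h(x)$ has nonnegative covariances. Pitt's correlation inequality [23] therefore gives

$$\langle\Sigma_x^2\min(1,\Psi_x)\rangle\le\langle\Sigma_x^2\rangle\,\langle\min(1,\Phi_0)\rangle .$$

Take $T=T_i$ in Eqs. (5.5) and (5.6), and use Eqs. (5.10) and (5.11) together with $\log L\le C\log t$. The square of the norm in Eq. (5.9) is at most

$$C(T_1\cdots T_{i-1})^2\exp\left(8i(\log t)^{2/3}-\frac{c\,(\log t)^{1-2\cdot10^{-i}}}{\log\log t}\right)+o(1).$$

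The exponent $1-2\cdot10^{-i}$ exceeds both $2/3$ and $1-10^{-(i-1)}$. The bound thus tends to zero, which proves Eq. (5.2).

# VI. ANALYSIS OF RESULTS

It remains to pass from resolvents to fixed times. For admissible $w$, stationarity gives $\|Q_sw-w\|\le Ct^{-1/3}v(s)^{1/2}$. By Eq. (2.5),

$$\|\alpha Rw-w\|\le C\beta^{-1/3}+o(1), \tag{6.1}$$

where $C$ is independent of $\nu_0$. Likewise $\|\bar Q_1w-w\|\to0$, and Eq. (2.4) then gives $\|\nabla\bar Q_1w\|\to0$. Hence $\|w-e^{-S_1}w\|\to0$. Equations (4.3) and (5.2) now yield

$$\limsup_{t\to\infty}\,\limsup_{N\to\infty}\|\alpha(R_d-R)w\|\le\varepsilon, \tag{6.2}$$

uniformly over the points in Eq. (5.1).

Next use the Trotter-Kato identity,

$$R_d(Q_s-P_s)R=\int_0^sP_{s-s'}(R-R_d)Q_{s'}\,ds' .$$

Multiply by $\alpha^2$ and apply it to $w$, with $s\le Ct$. Every $Q_{s'}w$ is admissible, so the right side has norm at most $C\beta\varepsilon$ in the limit. Equations (6.1) and (6.2) remove the outer resolvents on the left. Therefore

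$$\limsup_{t\to\infty}\,\limsup_{N\to\infty}\|(P_s-Q_s)w\|\le C(\beta^{-1/3}+\beta\varepsilon). \tag{6.3}$$

By the Markov property, a joint characteristic function of heights is an alternating product of semigroups and unimodular factors $\exp[it^{-1/3}q_jh(y_j)]$. Replace $P$ by $Q$ one factor at a time, starting from the latest time. At each step the function acted on is admissible, so Eq. (6.3) bounds the error.

The resulting KPZ characteristic function tends to that of $\mathfrak h$, whatever the value of $\nu_0$. Taking $\varepsilon=\beta^{-2}$ and then $\beta\to\infty$ completes the proof of Eq. (1.4).

We can now admit a linear instability. Let

$$d_\nu(k)=\max(\kappa k^2-\nu,\ \kappa k^2/2).$$

*Add to Eq. (1.1), with $\nu>0$, the noise of Eq. (1.2) for $d=d_\nu$. Keep the initial data, cutoff and centering. If $t^2\le L\le t^{n_0}$ and $\nu^{5/2}Lt\to0$, then Eq. (1.4) holds.*

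To prove this, note that $d_\nu$ satisfies Eq. (1.3) uniformly, and that $|d_\nu-\kappa k^2|\le\nu\to0$. Make the choices of Sec. IV for $d=\kappa k^2$. Equation (4.2) acquires only the extra term $C_\delta\nu^2$, so Eq. (1.4) holds for Eq. (1.2) with $d=d_\nu$.

The unstable equation differs from this process by the drift $k^2(\nu-\kappa k^2/2)h_k$ on the modes $0<k^2<2\nu/\kappa$. By Girsanov's formula, the relative entropy of the stationary path law with respect to the unstable one, up to time $Ct$, is at most

$$Ct\sum_{0<k^2<2\nu/\kappa}\frac{k^4\nu^2\langle|h_k|^2\rangle}{d_\nu(k)}\le C\nu^{5/2}Lt .$$

Pinsker's inequality shows that the total variation distance between the two laws tends to zero, which proves the claim.

For example, take $L=t^2$ and $t^{-4/3}\ll\nu\ll t^{-6/5}$. All wavelengths comparable to the correlation length $t^{2/3}$ are then linearly unstable. The instability is still too slow to form cells within the time $t$.

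# VII. SUMMARY AND FUTURE OUTLOOK

We have proved that stationary noisy interfaces of KS type converge to the KPZ fixed point at fixed coupling, without a positive bare surface tension. No closure is assumed, and the scale factors are exact. They depend on the nonlinearity $\lambda$ and the slope variance $\chi$, but not on the damping. The long waves need not feel any damping or noise directly. As in the picture of Chow and Hwa, they are stabilized through their coupling to the drift rate of the short waves, which here produces the positive term (3.11).

The proof needs the noise to be matched to the damping, so that the invariant measure is Gaussian. It therefore does not settle Yakhot's conjecture for the noiseless equation, or for a fixed unstable $\nu>0$ as $t\to\infty$. An extension to those cases would first require control of the invariant measure of the cellular chaotic state.

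# APPENDIX A: REMOVAL OF THE RESIDUAL TENSION

Fix $L$ and a time horizon, on which constants may now depend, and let $\delta_N\le CN^{-4}$. Couple the equations for $d$ and $d+\delta_N$ by giving them the same initial data and adding an independent noise to the second. Let $u,u'$ be their slopes, projected onto $|k|\le N$, and put $\Delta=u'-u$.

Use Duhamel's formula with the multiplier $e^{-sk^2d(k)}$. The extra damping and noise contribute a term $e(s)$ whose $H^1$ norm is $O((\delta_NN)^{1/2})$ in every moment. By Eq. (1.3), the multiplier gains three derivatives at the cost $Cs^{-3/4}$. Multiplication maps $H^{-1}\times H^1$ into $H^{-1}$. Hence

$$\|\Delta(s)\|_{H^1}\le\|e(s)\|_{H^1}+C\int_0^s(s-s')^{-3/4}\|u+u'\|_{H^{-1}}\|\Delta\|_{H^1}\,ds' .$$

By stationarity, all moments of $\|u+u'\|_{H^{-1}}$ are bounded uniformly in $N$. Hölder's inequality with exponent 5 and Gronwall's lemma show that $\Delta\to0$ in probability, both at fixed times and in $L^5_sH^1$.

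The mean heights differ by $L^{-1}\iint(u+u')\Delta$ and a vanishing noise, so their difference also tends to zero. The difference of the two semigroups thus tends to zero on bounded Lipschitz functions of finitely many modes. By density and contractivity it tends to zero strongly, and so does the difference of the resolvents.

# APPENDIX B: THE KPZ EQUATION ON A LARGE RING

Set $\nu_0=1$, and let $s$ be large, $L\ge cs^2$ and $|y|\le s$. Drive the stochastic heat equations on the ring and on the line with the same noise on $[-L/2,L/2]$. Construct the initial bridge from the initial Brownian motion by subtracting a Gaussian slope of variance $1/L$.

Restrict both partition functions at $(y,s)$ to paths that stay in $|x|\le s^{7/6}$. The logarithms of the restricted functions differ by $O(s^{1/6})$ in $L^2$, because of the subtracted slope. Since $\mathbb E\,e^{h(x,0)}\le e^{|x|/2}$, the heat kernel bound shows that each discarded part has mean at most $Ce^{-cs^{4/3}}$.

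Up to unit time, all moments of the height increment are bounded uniformly in $L\ge1$. This follows from the positive moments of the stochastic heat equation and its negative moments on a fixed interval [24]. By stationarity, the $L^n$ norm of either height at $(y,s)$ is at most $C_ns$.

Thus, outside an event of probability smaller than any power of $1/s$, both partition functions exceed $e^{-s^{7/6}}$ and both discarded parts are below $e^{-2s^{7/6}}$. Hölder's inequality controls the exceptional event, and we obtain

$$\|h_{\rm ring}(y,s)-h_{\rm line}(y,s)\|_{L^2}\le Cs^{1/6}.$$

Centering does not increase this norm. Since $s^{1/6}\ll s^{1/3}$, the limit (1.4) and the variance bound for $s\le t$ pass from the line to the ring. For $s>t$, subadditivity of $v^{1/2}$ gives Eq. (2.5).

# REFERENCES

[1] V. Yakhot, Phys. Rev. A **24**, 642 (1981).

[2] M. Kardar, G. Parisi, and Y.-C. Zhang, Phys. Rev. Lett. **56**, 889 (1986).

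[3] C. C. Chow and T. Hwa, Physica D **84**, 494 (1995).

[4] K. Sneppen, J. Krug, M. H. Jensen, C. Jayaprakash, and T. Bohr, Phys. Rev. A **46**, R7351 (1992); D. Roy and R. Pandit, Phys. Rev. E **101**, 030103 (2020).

[5] V. S. L'vov, V. V. Lebedev, M. Paton, and I. Procaccia, Nonlinearity **6**, 25 (1993); R. Cuerno and K. B. Lauritsen, Phys. Rev. E **52**, 4853 (1995); K. Ueno, H. Sakaguchi, and M. Okamura, Phys. Rev. E **71**, 046138 (2005).

[6] L. Gosteva, N. Wschebor, and L. Canet, arXiv:2607.15784; O. Coquand, arXiv:2607.17915.

[7] M. Goldman, M. Josien, and F. Otto, arXiv:1503.06059; B. Ingimarson, I. Kukavica, and Q. Xu, arXiv:2611.04134.

[8] K. Matetski, J. Quastel, and D. Remenik, Acta Math. **227**, 115 (2021).

[9] J. Quastel and S. Sarkar, J. Amer. Math. Soc. **36**, 251 (2023); B. Virág, arXiv:2008.07241.

[10] X. Wu, *The KPZ equation and the directed landscape*, arXiv:2301.00547.

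[11] M. Gubinelli and M. Jara, Stoch. PDE Anal. Comput. **1**, 325 (2013).

[12] M. Gubinelli and N. Perkowski, J. Amer. Math. Soc. **31**, 427 (2018); RIMS Kôkyûroku Bessatsu **B59**, 101 (2016).

[13] M. Hairer and J. Quastel, Forum Math. Pi **6**, e3 (2018).

[14] J. Quastel and B. Valkó, Commun. Math. Phys. **273**, 379 (2007).

[15] B. Landon, C. Noack, and P. Sosoe, Ann. Probab. **51**, 1139 (2023).

[16] M. Balázs, J. Quastel, and T. Seppäläinen, J. Amer. Math. Soc. **24**, 683 (2011).

[17] C. Villani, *Hypocoercivity*, Mem. Amer. Math. Soc. **202** (2009).

[18] *The infinitesimal generator of the KPZ fixed point*, arXiv:2612.39570.

[19] Y. Gu and T. Komorowski, arXiv:2408.14174.

[20] S. Das and W. Zhu, *Localization of the continuum directed random polymer*, arXiv:2203.03607.

[21] C. Borell, Invent. Math. **30**, 207 (1975).

[22] A. Prékopa, Acta Sci. Math. (Szeged) **34**, 335 (1973).

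[23] L. D. Pitt, Ann. Probab. **10**, 496 (1982).

[24] C. Mueller and D. Nualart, Electron. J. Probab. **13**, 2248 (2008).
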